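\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\title{The critical three-dimensional Ising dynamics is slower than diffusive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The renormalization group predicts that the dynamic critical exponent $z$ of a three-dimensional ferromagnet is strictly larger than $2$. We prove this for the Glauber dynamics of the nearest-neighbor Ising model. At the critical temperature, the relaxation time in a box of size $N$ is at least $cN^{2+\kappa}$ for some $\kappa>0$, for free, periodic and arbitrary fixed boundary conditions. Moreover, the magnetization is frozen under parabolic rescaling. The proof starts from recent static estimates and gains a constant factor on every scale, by conditioning on random surfaces.
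\end{abstract}
\maketitle

\section{Introduction}
This paper is about the critical dynamics of three-dimensional ferromagnets. Their standard continuum model is the $\Phi^4_3$ equation
\begin{equation}\label{eq:phi}
(\partial_t-\Delta+1)\phi=-\phi^3+\xi ,
\end{equation}
and this application is among the motivations that Jagannath and Perkowski give for their construction of its solutions \cite{JP}. The connection is a theorem when the range of the interaction diverges \cite{MW,GMW}. When the range is fixed, the parabolic scaling $t\sim|x|^2$ that underlies \eqref{eq:phi} is expected to fail at the critical point. Halperin, Hohenberg and Ma \cite{HHM,HH} predicted $t\sim|x|^z$ with $z>2$. The margin is small: simulations give $z\approx2.0245$ \cite{Has}.

Rigorous lower bounds in three dimensions have stopped at the diffusive value. The classical one says that the relaxation time is at least of the order of the susceptibility \cite{AH,Hal}, which corresponds to $z\ge2-\eta$, where $\eta$ is the anomalous dimension; see \cite{LS} for the planar case. Masaoka, Soejima and Watanabe \cite{MSW} proved the bound $cN^2/\log^2N$ for a system of size $N$, that is, $z\ge 2$.

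We prove that $z>2$ for the Ising model on $\Z^3$. Theorem~\ref{thm:main} gives the lower bound $cN^{2+\kappa}$. It also shows that the relaxation time grows faster than the susceptibility by a power, which rules out van Hove's conventional theory of critical slowing down \cite{HH}. Besides classical tools and the inequality of Ding, Song and Sun \cite{DSS}, we rely on three static estimates from the recent preprint of Li, Mei and Xia \cite{LMX}, which builds on work of Huang. They are stated in \eqref{eq:input}.

The idea is as follows. Conditioning a function on a random family of spheres, and averaging, lowers its Dirichlet energy by the diffusive factor. For each realization, the gradient at $x$ depends locally only on the spins near a plane through $x$, whose direction is random. If nothing more could be gained, the gradient of the optimal test function would correlate with functions of three transversal planes at once. Spatial mixing would then force it to have a sizeable local part. For an increasing function this requires correlations as strong as those of the free field, and those of the Ising model are weaker.

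Section~\ref{sec:main} states the result and reduces it to an estimate on a single scale, which is proved in Section~\ref{sec:scale}. Section~\ref{sec:ext} lists open directions. The mixing estimate is derived in the appendix.

\medskip\noindent\textit{Notation:} The symbol $\lesssim$ hides an absolute constant, $\lesssim_a$ hides one that may depend on $a$, and $\simeq$ denotes a bound in both directions. We write $\Lambda_n=[-n,n]^3\cap\Z^3$, and $B(x,r)$ for the closed Euclidean ball.

\section{Relaxation Times}\label{sec:main}
Let $\LL$ be $\Z^3$ or a discrete three-dimensional torus, and let $V\subset\LL$ be finite. On a torus, all scales $R$ below are at most $1/100$ of the side length. For $0\le\beta\le\beta_c$ and $h\in\R^V$ we consider
\begin{equation}\label{eq:mu}
\mu(\sigma)\propto\exp\Big(\beta\sum_{\{x,y\}\subset V,\ x\sim y}\sigma_x\sigma_y+\sum_{x\in V}h_x\sigma_x\Big),\qquad\sigma\in\{\pm1\}^V .
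\end{equation}
This class contains all fixed boundary conditions and is closed under conditioning on spins. No constant will depend on $V$, $\beta$ or $h$.

Norms and scalar products are those of $L^2(\mu)$. For $A\subset\LL$ let
\[
P_AF=\mu(F\mid\sigma_{V\setminus A}),\qquad\delta_A=1-P_A .
\]
We view $P_A$ both as an orthogonal projection and as the Markov kernel that resamples $A\cap V$. If $A\subset A'$, then $P_AP_{A'}=P_{A'}P_A=P_{A'}$. If $A$ and $A'$ are \emph{separated}, meaning disjoint and not joined by an edge, then $P_AP_{A'}=P_{A'}P_A=P_{A\cup A'}$. By the FKG inequality, $P_A$ preserves increasing functions, and
\begin{equation}\label{eq:fkg}
\ip{\delta_AF,H}\ge0\quad\text{if $F$ and $H$ are increasing in }\sigma_A .
\end{equation}

The Glauber dynamics has generator $-\cL$, where $\cL=\sum_x\delta_{\{x\}}$. Its Dirichlet form is $\cE(F)=\ip{F,\cL F}$ and its relaxation time is $\trel=\sup_F\Var(F)/\cE(F)$. Let $M_n=\sum_{x\in\Lambda_n}\sigma_x$.

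\begin{thm}\label{thm:main}
There are $\kappa,c>0$ with the following properties.
\begin{enumerate}
\item Let $\beta=\beta_c$. On $\Lambda_N$ with free, periodic or arbitrary fixed boundary conditions, and no other field,
\[
\trel\ge cN^{2+\kappa}.
\]
\item In the same setting, the stationary dynamics satisfies, for $1\le n\le cN$ and $t\ge1$,
\[
\E\big[(M_n(t)-M_n(0))^2\big]\lesssim\Big(\frac{t^{1/(2+\kappa)}}{n}\Big)^{3/2}\Var(M_n).
\]
\item For every measure \eqref{eq:mu} with $\LL=\Z^3$ we have $\trel\ge c\chi^{1+\kappa/2}$, where $\chi=|V|^{-1}\Var(\sum_x\sigma_x)$.
\end{enumerate}
\end{thm}

For $t$ of order $n^2$ the prefactor in (2) tends to zero. So the normalized block magnetization does not move on the time scale of \eqref{eq:phi}.

We first collect the static results that we quote. For an Ising ferromagnet on any finite graph, with the subscript denoting the field, \cite[Theorem 1.1 and Corollary 1.3]{DSS} state that
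\begin{equation}\label{eq:dss}
\ip{\sigma_x}_{h+h'}-\ip{\sigma_x}_{h-h'}\le2\ip{\sigma_x}_{h'},\qquad\Cov_h(\sigma_x,\sigma_y)\le\ip{\sigma_x\sigma_y}_0 .
\end{equation}
Here $h$ is arbitrary and $h'\ge0$. Infinite values are allowed, though not for both at the same vertex.

Let $\mu_c$ be the critical measure on $\Z^3$, let $G(x)=\mu_c(\sigma_0\sigma_x)$, and let $g(r)=G(\lceil r\rceil e_1)$. Let $\mu^+_R$ be the critical measure on $\Lambda_R$ with plus boundary condition, and $\pi(R)=\mu_R^+(\sigma_0)$. For $R\ge1$ and every event $E$ depending only on the spins in $\Lambda_R$,
\begin{equation}\label{eq:input}
\sum_{x\in\Lambda_R}G(x)^2\lesssim R^3g(R)^2,\qquad\pi(R)\lesssim\sqrt{g(R)},\qquad\mu^+_{4R}(E)\lesssim\mu_c(E).
\end{equation}
The first bound is due to Huang; see also Chang, Liu, Ma and Xu. We quote it as (UB) of \cite{LMX}, where both references are given. The second is \cite[Proposition 1.3]{LMX}, and the third is \cite[Proposition 3.1, (3.10)]{LMX} with $s=L$.

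Recall that $g$ is nonincreasing and $g(|x|_1)\le G(x)\le g(|x|_\infty)$ \cite{MMS}. Also, $\chi_R=\sum_{x\in\Lambda_R}G(x)$ satisfies $\chi_R/R^2\lesssim\chi_r/r^2$ for $r\le R$ \cite[Theorem 5.6]{ADC}. With the first bound in \eqref{eq:input} and Cauchy--Schwarz, this gives
\begin{equation}\label{eq:g}
\chi_R\simeq R^3g(R),\qquad\Big(\frac rR\Big)^{3/2}\lesssim\frac{g(R)}{g(r)}\lesssim\frac rR,\qquad1\le r\le R .
\end{equation}
The following consequence of these facts is proved in the appendix.

\begin{lem}[Mixing]\label{lem:mix}
There are $\eta\in(0,1)$ and $K_0\ge2$ such that the following holds for every measure \eqref{eq:mu}. Let $r\ge1$, $R\ge K_0r$, $X\subset V\cap B(x,r)$ and $Y\subset V\setminus B(x,R)$. Then for all configurations $s,s',t$ the ratio
\[
\frac{\mu(\sigma_Y=t\mid\sigma_X=s)}{\mu(\sigma_Y=t\mid\sigma_X=s')}
\]
lies in $[1/2,2]$ and equals $1+O((r/R)^{(1+\eta)/2})$. The same is true with $X$ and $Y$ exchanged.
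\end{lem}

By averaging, these bounds also hold for the density of the law of $(\sigma_X,\sigma_Y)$ with respect to the product of its marginals.

For $r\ge1$ fix a maximal set $\cN_r\subset\LL$ whose points are at mutual distances at least $r$. We define a Dirichlet form on scale $r$ by
\[
\cL_r=\sum_{x\in\cN_r}\delta_{B(x,2r)},\qquad\cE_r(F)=\ip{F,\cL_rF}=\sum_{x\in\cN_r}\norm{\delta_{B(x,2r)}F}^2 .
\]
Every ball of radius $r$ around a site is contained in one of the blocks $B(x,2r)$. Also $\cN_1=\LL$, so that $\cE\le\cE_1$. Theorem~\ref{thm:scale} below provides an absolute constant $K$ such that for each $r\geq1$ and each increasing $F$ there is an increasing $H$ with
\begin{equation}\label{eq:step}
\cE_r(H)+K^{-3}\norm{F-H}^2\le\frac1{2K^2}\,\cE_{Kr}(F).
\end{equation}
The factor $K^{-2}$ is diffusive, and the factor $1/2$ produces $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
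Let $\kappa=\log2/\log K$, let $R$ be a power of $K$, and let $F$ be increasing. We apply \eqref{eq:step} successively with $r=R/K,R/K^2,\dots,1$. The $L^2$ errors are bounded by a geometric series, so we obtain $F_0$ with
\[
\norm{F-F_0}^2+R^{2+\kappa}\cE(F_0)\lesssim\cE_R(F).
\]
We have $0\le1-e^{-t\cL}\le1$ and $1-e^{-t\cL}\le t\cL$. Hence, for $t\ge1$ and the largest power $R$ of $K$ with $R^{2+\kappa}\le t$,
\begin{equation}\label{eq:freeze}
(1-e^{-t/\trel})\Var(F)\le\ip{F,(1-e^{-t\cL})F}\lesssim\cE_R(F).
\end{equation}
The middle term equals $\frac12\E[(F(t)-F(0))^2]$.

For (2) we may assume $R\le n$. By \eqref{eq:dss} and Griffiths' inequality, conditional covariances in a block are at most $G$. So $\cE_R(M_n)\lesssim n^3\chi_{4R}\lesssim n^3R^3g(R)$. If $c$ is small, then on $B(0,2K_0n)$ both $\mu$ and $\mu_c$ are mixtures of critical measures with fixed boundary conditions. By Lemma~\ref{lem:mix} their marginals on $\Lambda_n$ agree up to a factor $2$, so that $\Var(M_n)\gtrsim n^6g(n)$. Now \eqref{eq:g} gives $\cE_R(M_n)\lesssim(R/n)^{3/2}\Var(M_n)$, which proves (2).

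Testing with a single spin shows that $\trel\ge1$. Then (1) follows from (2) and the first inequality in \eqref{eq:freeze}, with $t=\trel$ and $n\simeq N$, after decreasing $c$. For (3) take $F=\sum_x\sigma_x$ and $t=\trel$. Since $\cE_R(F)\lesssim|V|\chi_{4R}\lesssim|V|R^2$, we get $\chi\lesssim\trel^{2/(2+\kappa)}$.
\end{proof}

\section{The Gain on One Scale}\label{sec:scale}
It remains to establish the estimate that was iterated above.

\begin{thm}\label{thm:scale}
There is $K\ge2$ such that for every measure \eqref{eq:mu}, every $r\ge1$ and every increasing $F$, the function $H=(1+K^3\cL_r)^{-1}F$ is increasing and satisfies \eqref{eq:step}.
\end{thm}

Throughout this section $K$ is large, implicit constants do not depend on it, and
\[
R=Kr,\qquad\ell=\sqrt K,\qquad b_x=B(x,2r),\qquad\delta_x=\delta_{b_x}.
\]
Sums over $x$ run over $\cN_r$. For a unit vector $\omega$ and $a\ge3$ we consider the slab and the annulus
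\[
S(x,\omega)=\{y:|(y-x)\cdot\omega|\le C_1r\},\qquad\Omega(x,a)=B(x,\ell r)\setminus B(x,ar).
\]
The absolute constant $C_1\ge3$ is fixed in the proof of Lemma~\ref{lem:smooth}. We write $d\omega$ for the uniform probability measure on the sphere.

\subsection{A random smoothing}
The first lemma gives the diffusive bound. The point is that it involves only the part of $\delta_xH$ that can be seen from a random slab.

\begin{lem}\label{lem:smooth}
For every $F$ there is $\bar F$ with $\norm{F-\bar F}^2\lesssim\cE_R(F)$ such that, for all $H$,
\[
\ip{\cL_rH,\bar F}^2\lesssim\frac{\cE_R(F)}{K^2}\Big(\frac{\cE_r(H)}\ell+\sum_x\int\norm{P_{B(x,\ell r)\setminus S(x,\omega)}\delta_xH}^2d\omega\Big).
\]
\end{lem}

\begin{proof}
\emph{Construction.} There is an absolute constant $m$ such that any $\cN_s$ can be colored with $m$ colors so that points of equal color are more than $20s$ apart. Let $s=R/(7+15m)$; we may assume $s\ge100r$. Partition $\LL$ into cells $C_q\subset B(q,r)$, $q\in\cN_r$.

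For each $z\in\cN_s$ take independent uniform random variables: $c_z$ in the continuum ball $B(z,s)$, $t_z\in[4s,5s]$, and $U_{z,q}\in[0,24r]$ for $q\in\cN_r$. Define a ball with a rough boundary, and its shell, by
\[
D_z=\bigcup\{C_q:|q-c_z|+U_{z,q}\le t_z\},\qquad\Sigma_z=\{y:\big||y-c_z|-t_z\big|\le30r\}.
\]
Then $B(z,2s)\subset D_z\subset B(z,7s)$. If $y\notin\Sigma_z$, then $B(y,3r)$ is contained in $D_z$ or disjoint from it.

Apply all the operators $P_{D_z}$ to $F$, one color after another. Let $F_z$ be the function to which $P_{D_z}$ is applied, let $F'$ be the final result, and set $\bar F=\E F'$. In this proof $\E$ refers to the auxiliary randomness.

Suppose that $y$ lies in no shell. Then $\delta_{B(y,2r)}$ commutes with every $P_{D_z}$ and annihilates at least one of them, so $\delta_{B(y,2r)}F'=0$. Therefore $F'$ depends only on the spins in $\bigcup_z\Sigma_z$, and $\delta_xF'=0$ unless $x$ lies in a shell.

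\emph{The $L^2$ error.} Let $P$ be a product of operators of one color. For every $f$ and $\rho$,
\[
\norm{\delta_{B(z,\rho)}Pf}\le\norm{\delta_{B(z,\rho+15s)}f}.
\]
Indeed, the factors whose domains are separated from $B(z,\rho)$ commute with $\delta_{B(z,\rho)}$ and can be dropped. The other factors fix $P_{B(z,\rho+15s)}f$, which $\delta_{B(z,\rho)}$ annihilates. Using this at most $m$ times, we get
\begin{equation}\label{eq:ez}
\norm{\delta_{B(z,7s)}F_z}^2\le e_z:=\norm{\delta_{B(z,R)}F}^2,\qquad\sum_ze_z\lesssim\cE_R(F).
\end{equation}
The increments $\delta_{D_z}F_z$ of one color are orthogonal, since the corresponding projections commute. So $\norm{F-F'}^2\lesssim\cE_R(F)$, and the same holds for $\bar F$.

\emph{The energy.} We claim that
\begin{equation}\label{eq:cacc}
\E\,\cE_r(F')\lesssim K^{-1}\cE_R(F).
\end{equation}
Fix $z$, condition on $F_z$ and $c_z$, and write $D=D_z$. Given $t_z$, the cells belong to $D$ independently. Call $q$ \emph{active} if $0<t_z-|q-c_z|<24r$, and let
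\[
\Delta_q=\norm{P_{D\setminus C_q}F_z-P_{D\cup C_q}F_z}^2=\norm{P_{D\setminus C_q}F_z}^2-\norm{P_{D\cup C_q}F_z}^2 .
\]
By Russo's formula, the derivative of $\E[\norm{P_DF_z}^2\mid t_z]$ in $t_z$ is $-(24r)^{-1}\sum_{q\text{ active}}\E[\Delta_q\mid t_z]$. The total decrease is at most $e_z$ by \eqref{eq:ez}. Averaging over $t_z$ gives
\begin{equation}\label{eq:russo}
\E\sum_{q\text{ active}}\Delta_q\le\frac{24r}s\,e_z .
\end{equation}

For $x\in\cN_r$ consider the boundedly many cells that meet $B(x,3r)$. If $t_z-|x-c_z|\ge12r$, add all of them to $D$; otherwise remove all of them. Call the new set $D^x$, and let $\gamma_{z,x}=\norm{P_DF_z-P_{D^x}F_z}$. In both cases $\delta_x$ commutes with $P_{D^x}$, so
\begin{equation}\label{eq:rec}
\norm{\delta_xP_{D_z}F_z}\le\norm{\delta_xF_z}+\gamma_{z,x}.
\end{equation}
Each of these cells has $|q-x|\le4r$. Given $t_z$, it is therefore already in the desired state with probability at least $1/3$, and almost surely so if it is not active. Change the cells one at a time. Every intermediate set has a law with bounded density with respect to that of $D$. Hence $\E\gamma_{z,x}^2$ is bounded by a constant times the terms of \eqref{eq:russo} with $|q-x|\le4r$, and $\E\sum_x\gamma_{z,x}^2\lesssim e_z/K$.

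The left side of \eqref{eq:rec} vanishes for at least one $z$, so $\norm{\delta_xF'}\le\sum_z\gamma_{z,x}$. This sum has boundedly many nonzero terms, and \eqref{eq:cacc} follows.

\emph{The pairing.} Suppose that $x\in\Sigma_z$ and that no other shell meets $B(x,\ell r)$. Let $\omega=(x-c_z)/|x-c_z|$. Since $(\ell r)^2/s\lesssim r$, we can fix $C_1$ so that $\Sigma_z\cap B(x,\ell r)\subset S(x,\omega)$. Then $\delta_xF'$ does not depend on the spins in $B(x,\ell r)\setminus S(x,\omega)$, and
\[
|\ip{\delta_xH,\delta_xF'}|\le\norm{P_{B(x,\ell r)\setminus S(x,\omega)}\delta_xH}\,\norm{\delta_xF'}.
\]
Given $c_z$, the probability that $x\in\Sigma_z$ is $O(1/K)$, and it is zero unless $|x-c_z|\le6s$. As $c_z$ has density $O(s^{-3})$, the law of $\omega$ restricted to this event is at most $O(1/K)\,d\omega$.

By independence, the probability that $x$ lies in one shell while a second shell meets $B(x,\ell r)$ is $O(K^{-1}\ell^{-1})$. In that case we use the bound $\norm{\delta_xH}\norm{\delta_xF'}$. Since $\ip{\cL_rH,\bar F}=\E\sum_x\ip{\delta_xH,\delta_xF'}$, Cauchy--Schwarz and \eqref{eq:cacc} finish the proof.
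\end{proof}

\subsection{Controlling the gradient}
We now show that the integral in Lemma~\ref{lem:smooth} is small when $H$ is increasing and $\cL_rH$ is small. We need the following estimate, whose proof is postponed to Section~\ref{sec:doeblin}. Inequalities between kernels are pointwise.

\begin{lem}[Resampling]\label{lem:doeblin}
Let $W\subset V$ have diameter at most $\rho$, and let $U_1,\dots,U_m\subset W$. Assume that for each $y\in W$ there is $i$ with $B(y,\theta\rho)\cap W\subset U_i$. Then $T=P_{U_1}\cdots P_{U_m}$ satisfies $T^j\le2P_W$ for some $j$ that depends only on $\theta$ and $m$. Moreover, for all $f$,
\[
\norm{\delta_Wf}\lesssim_{\theta,m}\sum_i\norm{\delta_{U_i}f}.
\]
\end{lem}

Taking for $U_i$ the intersections of a ball with the blocks $b_x$, we get
\begin{equation}\label{eq:compare}
\sum_x\norm{\delta_{B(x,ar)}f}^2\lesssim_a\cE_r(f).
\end{equation}

The next lemma says that a gradient which is visible from many slabs is visible from a small ball.

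\begin{lem}[Three planes]\label{lem:planes}
For every $\epsilon\in(0,1)$ there are $a\ge3$ and $C_\epsilon$ such that, for $\ell\ge C_\epsilon$, every increasing $H$ and every $x$,
\[
\int\norm{P_{B(x,\ell r)\setminus S(x,\omega)}\delta_xH}^2d\omega\le\epsilon\norm{\delta_xH}^2+C_\epsilon\,\ell^{\eta/4}\norm{P_{\Omega(x,a)}\delta_xH}^2 .
\]
\end{lem}

\begin{proof}
\emph{Reduction to positive functions.} Enumerate the sites $y_1,y_2,\dots$ of $b_x\cap V$, and let
\[
u_j=\sigma_{y_j}\big(P_{\{y_1,\dots,y_{j-1}\}}-P_{\{y_1,\dots,y_j\}}\big)H .
\]
Since $P_{\{y_1,\dots,y_{j-1}\}}H$ is increasing, $u_j\ge0$. If $A$ is separated from $b_x$, then $P_A$ commutes with these projections and with multiplication by $\sigma_{y_j}$. So $\norm{P_A\delta_xH}^2=\sum_j\norm{P_Au_j}^2$. It therefore suffices to prove the inequality with $\delta_xH$ replaced by an arbitrary $u\ge0$.

Normalize $\norm u=1$, and let $v_\omega=P_{B(x,\ell r)\setminus S(x,\omega)}u$. We may assume $\int\mu(uv_\omega)d\omega>\epsilon$, and we must show that $\norm{P_{\Omega(x,a)}u}^2\gtrsim_\epsilon\ell^{-\eta/4}$.

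\emph{Choice of three directions.} Let $E_\omega=\{v_\omega\ge\epsilon u/2\}$. Since $\norm{v_\omega}\le1$, we have $\mu(uv_\omega)\le\epsilon/2+\mu(u^21_{E_\omega})^{1/2}$. Hence $\int\mu(u^21_{E_\omega})d\omega\ge\epsilon^2/4$, and by Jensen's inequality
\[
\iiint\mu\big(u^21_{E_{\omega_1}\cap E_{\omega_2}\cap E_{\omega_3}}\big)\,d\omega_1d\omega_2d\omega_3\ge(\epsilon^2/4)^3=:2\epsilon'.
\]
Choose $\theta=\theta(\epsilon)\in(0,1)$ so that the triples with $|\det(\omega_1,\omega_2,\omega_3)|<\theta$ have measure less than $\epsilon'$. Then there is a triple with $|\det|\ge\theta$ for which $w=u1_{E_{\omega_1}\cap E_{\omega_2}\cap E_{\omega_3}}$ satisfies
\[
\norm w^2\ge\epsilon',\qquad w\le u,\qquad w\le2v_{\omega_i}/\epsilon\quad(i=1,2,3).
\]
Set $S_i=S(x,\omega_i)$, $a=6C_1/\theta$ and $\Omega=\Omega(x,a)$.

\emph{A lower bound.} Let $A_1,\dots,A_J$ be subsets of $\Omega$, each disjoint from one of the three slabs. We claim that
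\begin{equation}\label{eq:lower}
\ip{w,P_{A_1}\cdots P_{A_J}w}\ge\epsilon'(\epsilon^2\epsilon'/4)^J.
\end{equation}
The argument is the entropy proof of the Blakley--Roy inequality for paths. Let $Q=w^2\mu/\norm w^2$. Sample $\sigma^0$ from $Q$, and obtain $\sigma^j$ from $\sigma^{j-1}$ by resampling $A_j$ under $Q$. Each $\sigma^j$ has law $Q$, and the $j$th step has density $w^2/P_{A_j}(w^2)$ with respect to $P_{A_j}$. Thus
\[
\frac{\ip{w,P_{A_1}\cdots P_{A_J}w}}{\norm w^2}\ge\E\Big[\frac{w(\sigma^J)}{w(\sigma^0)}\prod_{j=1}^J\frac{P_{A_j}(w^2)}{w^2}(\sigma^j)\Big]\ge\prod_{j=1}^JQ\Big(\frac{w^2}{P_{A_j}(w^2)}\Big)^{-1},
\]
where the last step applies Jensen's inequality twice to the logarithm. If $A_j\cap S_i=\emptyset$, then $v_{\omega_i}$ does not depend on the spins in $A_j$. Bounding the numerator by $4v_{\omega_i}^2/\epsilon^2$, we get $Q(w^2/P_{A_j}(w^2))\le4/(\epsilon^2\epsilon')$. This proves \eqref{eq:lower}.

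\emph{An upper bound.} Let $M=\max\{2K_0,16^{4/\eta}\}$. For large $\ell$, choose radii $ar=\rho_0<\dots<\rho_k=\ell r$ with consecutive ratios in $[M,M^2]$. Then $16^k\le\ell^{\eta/4}$. For $0<j<k$ consider the layers $Z_j=\{y:\rho_j<|y-x|\le\rho_j+1\}$, and let
\[
W_0=\Omega\setminus\bigcup_{j\text{ even}}Z_j,\qquad W_1=\Omega\setminus\bigcup_{j\text{ odd}}Z_j .
\]
Each of these sets is a union of at most $k$ separated annuli. In each annulus, the outer radius is at most $M^4$ times the inner one.

Resampling $W_1$ produces independent samples on the even layers. By Lemma~\ref{lem:mix}, the law of each changes by a factor at most $4$ when the spins on the two neighboring odd layers are changed. Subsequently resampling $W_0$ retains, inside $\Omega$, only the even layers. So the kernels $P_{W_1}P_{W_0}(\sigma,\cdot)$ for starting points that agree outside $\Omega$ are within a factor $4^k$ of each other. Averaging one starting point with $P_\Omega$ gives
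\[
P_{W_1}P_{W_0}\le4^kP_\Omega .
\]

The determinant bound implies $\max_i|(y-x)\cdot\omega_i|\ge\theta|y-x|/3$. If $y$ lies in one of the annuli, of inner radius $\rho\ge ar$, then $B(y,\theta\rho/6)$ therefore misses one of the slabs. So Lemma~\ref{lem:doeblin} applies to each annulus $A$, with $U_i=A\setminus S_i$ and with an exponent $j$ that depends only on $\epsilon$. Operators in separated annuli commute, whence
\[
T_i:=\big(P_{W_i\setminus S_1}P_{W_i\setminus S_2}P_{W_i\setminus S_3}\big)^j\le2^kP_{W_i},\qquad i=0,1 .
\]
Now apply \eqref{eq:lower} with $J=6j$:
\[
1\lesssim_\epsilon\ip{w,T_1T_0w}\le16^k\ip{w,P_\Omega w}\le\ell^{\eta/4}\norm{P_\Omega u}^2.\qedhere
\]
\end{proof}

The last ingredient shows that the part visible from a small ball is polynomially small. Here it matters that the exponent in Lemma~\ref{lem:mix} exceeds $1/2$.

\begin{lem}\label{lem:local}
Let $a\ge3$ and $\ell\ge8K_0a$. For every increasing $H$,
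\[
\sum_x\norm{P_{\Omega(x,a)}\delta_xH}^2\lesssim_a\ell^{-\eta/2}\big(\cE_r(H)+\ell^2\norm{\cL_rH}^2\big).
\]
\end{lem}

\begin{proof}
\emph{Localization.} For $\alpha\in\cN_{\ell r/8}$ choose $\varphi_\alpha\ge0$, supported in $B(\alpha,\ell r/4)$ and with Lipschitz constant $O(1/(\ell r))$, such that $\sum_\alpha\varphi_\alpha^2=1$. Let $\vartheta_\alpha=\sum_x\varphi_\alpha(x)\delta_xH$. Then
\[
\sum_\alpha\norm{\vartheta_\alpha}^2=\norm{\cL_rH}^2-\frac12\sum_{x,x'}\sum_\alpha(\varphi_\alpha(x)-\varphi_\alpha(x'))^2\ip{\delta_xH,\delta_{x'}H}.
\]
As in Knabe's argument \cite{Kna}, for separated blocks the last scalar product equals $\norm{\delta_x\delta_{x'}H}^2\ge0$. All other pairs have $|x-x'|\le5r$. Therefore
\begin{equation}\label{eq:knabe}
\sum_\alpha\norm{\vartheta_\alpha}^2\lesssim\norm{\cL_rH}^2+\ell^{-2}\cE_r(H).
\end{equation}

\emph{A test function.} Fix $\alpha$ and the spins outside $B_\alpha=B(\alpha,\ell r/2)$, and let $\nu$ be the conditional measure. For $x$ with $\varphi_\alpha(x)>0$, let $I=B(x,ar)$ and $I'=B(x,K_0ar)$. Then $I'\subset B_\alpha\subset B(x,\ell r)$. Write $s$ for the spins in $I$ and $\zeta$ for those outside $I'$, and define
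\[
u_x=P_{B_\alpha\setminus I}\delta_xH,\qquad f(s,\zeta)=\nu(H\mid s,\zeta),\qquad Y_x(s)=\sum_\zeta f(s,\zeta)\nu(\zeta).
\]
The function $Y_x$ is increasing.

If $s\ge s'$ differ only in $b_x$, then they induce the same law outside $I$. Lemma~\ref{lem:mix} gives
\[
0\le u_x(s)-u_x(s')=\sum_\zeta\big(f(s,\zeta)-f(s',\zeta)\big)\nu(\zeta\mid s)\le2\big(Y_x(s)-Y_x(s')\big).
\]
So $u_x$ and $2Y_x-u_x$ are increasing in the spins of $b_x$. Since $\delta_xu_x=u_x$, \eqref{eq:fkg} yields
\[
\nu(Y_x\,\delta_xH)=\nu(Y_xu_x)\ge\tfrac12\nu(u_x^2).
\]
Also $\nu(Y_{x'}\delta_xH)\ge0$ for all $x'$, again by \eqref{eq:fkg}. Set $Y=\sum_x\varphi_\alpha(x)Y_x$. As $\nu(\vartheta_\alpha)=0$, we obtain
\begin{equation}\label{eq:test}
\frac12\sum_x\varphi_\alpha(x)^2\nu(u_x^2)\le\nu(\vartheta_\alpha Y)\le\nu(\vartheta_\alpha^2)^{1/2}\Var_\nu(Y)^{1/2}.
\end{equation}

\emph{Its variance.} By Jensen's inequality and Lemma~\ref{lem:mix},
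\[
\Var_\nu(Y_x)\le\sum_{s,\zeta}\big(f(s,\zeta)-\nu(H\mid\zeta)\big)^2\nu(s)\nu(\zeta)\le2\nu\big((\delta_{B(x,K_0ar)}H)^2\big).
\]
Let $d=|x-x'|\ge3K_0ar$. The covariance of $Y_x$ and $Y_{x'}$ is unchanged if we replace them by their averages over $\nu$-resampling of the separated balls $B(x,d/3)$ and $B(x',d/3)$. By Lemma~\ref{lem:mix}, this multiplies each standard deviation by $O((ar/d)^{(1+\eta)/2})$. So for all $x,x'$ the correlation coefficient is $\lesssim_a(1+|x-x'|/r)^{-1-\eta}$. Its sum over $x'\in\cN_r\cap B_\alpha$ is $\lesssim_a\ell^{2-\eta}$, and thus
\[
\Var_\nu(Y)\lesssim_a\ell^{2-\eta}\sum_x\varphi_\alpha(x)^2\,\nu\big((\delta_{B(x,K_0ar)}H)^2\big).
\]

Insert this in \eqref{eq:test}, average over the spins outside $B_\alpha$, and sum over $\alpha$. Since $B_\alpha\setminus I\subset\Omega(x,a)$, we have $\norm{P_{\Omega(x,a)}\delta_xH}\le\norm{u_x}$. Cauchy--Schwarz and \eqref{eq:compare} then give
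\[
\sum_x\norm{P_{\Omega(x,a)}\delta_xH}^2\lesssim_a\Big(\sum_\alpha\norm{\vartheta_\alpha}^2\Big)^{1/2}\big(\ell^{2-\eta}\cE_r(H)\big)^{1/2}.
\]
The claim follows from \eqref{eq:knabe}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scale}}
The operator $(1+K^3\cL_r)^{-1}$ is an average of products of the kernels $P_{b_x}$, so $H$ is increasing. Let $\mathcal K$ denote the left side of \eqref{eq:step}. From $\cL_rH=K^{-3}(F-H)$ we get
\[
\mathcal K=\ip{\cL_rH,F},\qquad\cE_r(H)\le\mathcal K,\qquad\norm{\cL_rH}^2\le K^{-3}\mathcal K .
\]
Fix $\epsilon\in(0,1)$. For $K$ large depending on $\epsilon$, Lemmas~\ref{lem:planes} and~\ref{lem:local} give
\[
\sum_x\int\norm{P_{B(x,\ell r)\setminus S(x,\omega)}\delta_xH}^2d\omega\le\big(\epsilon+C'_\epsilon\ell^{-\eta/4}\big)\mathcal K .
\]
Write $\mathcal K=\ip{\cL_rH,\bar F}+\ip{\cL_rH,F-\bar F}$ and apply Lemma~\ref{lem:smooth}. This yields
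\[
\mathcal K^2\lesssim\big(\epsilon+C'_\epsilon\ell^{-\eta/4}+\ell^{-1}+K^{-1}\big)\,\mathcal K\,\frac{\cE_R(F)}{K^2},
\]
with an absolute implicit constant. Choosing first $\epsilon$ small and then $K$ large gives \eqref{eq:step}.\qed

\subsection{Proof of the resampling estimate}\label{sec:doeblin}
\begin{proof}[Proof of Lemma~\ref{lem:doeblin}]
Fix the spins outside $W$ and let $\rho'=\theta\rho/m$. Constants in this proof depend on $\theta$ and $m$.

Let $X,Y\subset W$ be at distance greater than $\rho'$. Then changing $\sigma_X$ changes the conditional law of $\sigma_Y$ by a bounded factor, whichever other spins are held fixed. Indeed, if $\rho'\ge K_0$, we cover $X$ by boundedly many balls of radius $\rho'/K_0$ centered in $X$. We change the spins in one ball at a time and apply Lemma~\ref{lem:mix}. If $\rho'<K_0$, then $|X|$ is bounded and the claim is clear from \eqref{eq:mu}.

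Let $Y_0=\emptyset$, and let $Y_i$ be the set of $y\in W$ such that $B(y,i\rho')\cap W\subset U_j$ for some $j\le i$. We show by induction that, after resampling $U_1,\dots,U_i$, the laws of $\sigma_{Y_i}$ for any two starting points agree up to a bounded factor.

Step $i+1$ conditions on the spins in $Z=Y_i\setminus U_{i+1}$ and in $X=W\setminus(Y_i\cup U_{i+1})$. Every point of $W$ within distance $\rho'$ of $Y_{i+1}$ lies in $Y_i\cup U_{i+1}$. So, up to a bounded factor, the conditional law of $\sigma_{Y_{i+1}}$ depends only on $\sigma_Z$. The induction hypothesis applies to the law of $\sigma_Z$, and this completes the step.

Since $Y_m=W$ and $P_WT=P_W$, we conclude that $cP_W\le T\le c^{-1}P_W$ for some $c\in(0,1)$. Write $T=cP_W+(1-c)T'$, where $T'$ is a Markov kernel that preserves $\mu$ and the spins outside $W$. Then $T^j\le(1+c^{-1}(1-c)^{j-1})P_W$, which gives the first claim. Moreover $\norm{Tf-P_Wf}\le(1-c)\norm{\delta_Wf}$, and therefore
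\[
c\norm{\delta_Wf}\le\norm{f-Tf}\le\sum_i\norm{\delta_{U_i}f}.\qedhere
\]
\end{proof}

\section{Possible extensions}\label{sec:ext}
By comparison of Dirichlet forms, Theorem~\ref{thm:main} holds for every reversible single-spin dynamics with bounded rates, such as the Metropolis dynamics. We do not prove any of the following.

\begin{itemize}
\item \textbf{The $\Phi^4_3$ equation:} In infinite volume, the equation is exponentially ergodic for all masses above the critical one \cite{BD,PW}. Its relaxation time should diverge with the Ising exponent $z$. Section~\ref{sec:scale} uses little beyond the Markov property, the FKG inequality and Lemma~\ref{lem:mix}. The main missing input is an analogue of \eqref{eq:input} for the $\Phi^4$ measures that is uniform in the mesh.

\item \textbf{The value of $\kappa$:} Our exponent is not explicit, because Lemma~\ref{lem:eta} below uses compactness. Even with an explicit $\eta$, the losses in Lemma~\ref{lem:planes} would make it far smaller than $0.0245$. We also do not show that $\log\trel/\log N$ converges.

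\item \textbf{Several components:} For the $O(n)$ models one again expects $z>2$. Lemma~\ref{lem:smooth} needs only the Markov property. Lemmas~\ref{lem:mix}, \ref{lem:planes} and~\ref{lem:local} rely on monotonicity, for which a substitute would be required.
\end{itemize}

\appendix
\section{Some static estimates}
Here we derive Lemma~\ref{lem:mix} from \eqref{eq:dss} and \eqref{eq:input}. The static theory has advanced quickly (see the references in \cite{LMX}), and we claim no priority for the statements in this appendix. We write $\sigma(q)=\sum_yq_y\sigma_y$.

We start with an inequality of Simon type. The idea of compensating the magnetization on a separating set while changing the couplings is taken from \cite{LMX}, who credit Chang, Liu, Ma and Xu with a related use of compensating fields.

\begin{lem}\label{lem:simon}
Consider a zero-field ferromagnet on a finite graph. Let $\Sigma$ be a nonempty set of vertices that separates $u,v\notin\Sigma$. For a vertex $w$ let
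\[
k_w=\sup\big\{\ip{\sigma_w\sigma(q)}:\ q\ge0\text{ supported in }\Sigma,\ \ip{\sigma(q)^2}=1\big\}\le1 .
\]
Then $\ip{\sigma_u\sigma_v}\le2k_uk_v$.
\end{lem}

\begin{proof}
Let $J$ denote the couplings and fix $a,b>0$. For $0\le J'\le J$ let
\[
\Phi(J')=\min_q\ip{(a\sigma_u+b\sigma_v-\sigma(q))^2}_{J'},
\]
where $q\ge0$ is supported in $\Sigma$. The covariance matrix is positive definite, so the minimizer is unique and $\Phi>0$. Let $X=a\sigma_u+b\sigma_v-\sigma(q)$ for this minimizer, and let $m_y=\ip{X\sigma_y}_{J'}$. Optimality gives $m\le0$ on $\Sigma$ and $q_ym_y=0$. Hence $\Phi(J')=am_u+bm_v$.

Perturb the measure by $e^{tX}$. By \eqref{eq:dss}, the covariance of $\sigma_y$ and $\sigma_{y'}$ is maximal at $t=0$. Its second derivative there is $\Cov(X^2,\sigma_y\sigma_{y'})-2m_ym_{y'}$. By the envelope theorem,
\[
\partial\Phi/\partial J'_{yy'}=\Cov(X^2,\sigma_y\sigma_{y'})\le2m_ym_{y'} .
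\]

For $\epsilon>0$, let $J'$ maximize $\Phi(J')-\epsilon\sum_eJ'_e$. Then $m_ym_{y'}>0$ on every edge with $J'_{yy'}>0$. A path of such edges from $u$ to $v$ would meet $\Sigma$, so $m$ would be negative along it. This contradicts $am_u+bm_v>0$. Thus $\ip{\sigma_u\sigma_v}_{J'}=0$, and the choice $q=0$ shows that $\Phi(J')\le a^2+b^2$. Letting $\epsilon\to0$, we get
\[
a^2+b^2\ge\Phi(J)\ge a^2+b^2+2ab\ip{\sigma_u\sigma_v}-(ak_u+bk_v)^2 .
\]
It remains to optimize over $a$ and $b$.
\end{proof}

For integers $1\le r<R$, consider the critical zero-field model in which $\Lambda_r$ is contracted to a vertex $u$ and $\Z^3\setminus\Lambda_R$ to a vertex $v$. Let $p(r,R)=\ip{\sigma_u\sigma_v}$.

\begin{lem}\label{lem:p}
We have $p(r,R)\lesssim\sqrt{g(R)/g(r)}$.
\end{lem}

\begin{proof}
Let $E$ be the event that all spins in $\Lambda_r$ are plus, and let $m(y)=\mu_c(\sigma_y\mid E)$. By monotonicity and the third bound in \eqref{eq:input}, the function $f=\mu_c(E\mid\sigma_{\Z^3\setminus\Lambda_{4r}})/\mu_c(E)$ is bounded by an absolute constant.

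For $j\ge1$ let $s_j=2^{j+2}r$ and $\Sigma_j=\{|y|_\infty=s_j\}$. Among the variables $X=\sigma(q)$ with $q\ge0$ supported in $\Sigma_j$ and $\mu_c(X^2)=1$, let $X_j$ maximize $\mu_c(fX)=\sum_yq_ym(y)$. Call the maximum $\theta_j$. Every such $q$ has total mass at most $g(6s_j)^{-1/2}$. So \eqref{eq:g} gives, for $i<j$,
\[
\mu_c(X_iX_j)\le\frac{g(s_j/2)}{\sqrt{g(6s_i)g(6s_j)}}\lesssim2^{-(j-i)/2}.
\]
By Cauchy--Schwarz, $\sum_{j\le n}\theta_j\lesssim\sqrt n$. We can therefore fix $j\lesssim1$ with $\theta_j\le1/4$. We may assume $R\ge2s_j$, since otherwise the claim follows from \eqref{eq:g}.

In the contracted model, let $m^{\pm\pm}(y)$ be the mean of $\sigma_y$ given the values of $(\sigma_u,\sigma_v)$, and let $p=p(r,R)$. For $y\in\Sigma_j$, spin-flip symmetry gives
\[
\ip{\sigma_y\sigma_v}=\frac{m^{++}(y)-m^{+-}(y)}2+p\,\frac{m^{++}(y)-m^{-+}(y)}2\le\pi(\lfloor R/2\rfloor)+p\,m(y).
\]
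For the inequality we used the first bound in \eqref{eq:dss} on the uncontracted graph, followed by Griffiths' inequality.

Contraction increases correlations. So Lemma~\ref{lem:simon} with $\Sigma=\Sigma_j$ yields
\[
p\le2k_v\le\frac{2\pi(\lfloor R/2\rfloor)}{\sqrt{g(6s_j)}}+2\theta_jp .
\]
We absorb the last term and use \eqref{eq:input} and \eqref{eq:g}.
\end{proof}

Next we show that the infrared bound is not sharp. The reason is that the conditional mean of a spin given a half-space is bounded, whereas for the free field it is linear. That canonical decay forces a free field is familiar from the Jost--Schroer--Pohlmeyer theorem.

\begin{lem}\label{lem:eta}
There is $\eta\in(0,1)$ such that $g(R)/g(r)\lesssim(r/R)^{1+\eta}$ for $1\le r\le R$.
\end{lem}

\begin{proof}
For a test function $\psi$ write $\sigma_s(\psi)=s^{-3}\sum_y\psi(y/s)\sigma_y$. Fix a smooth probability density $f$ that is radial about $e_1$ and supported in $B(e_1,1/2)$. Let $\bar f$ be its reflection in $\{x_1=0\}$. Call $\psi\ge0$ \emph{admissible} if it is smooth, has compact support in $\{x_1<0\}$, and has mass at least $1/5$ in $B(0,2)$.

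\emph{Nonlinearity.} We claim that for admissible $\psi$ and $s\ge s_0(\psi)$,
\begin{equation}\label{eq:nonlin}
\mu_c\big(\sigma_s(\psi)^2-2\sigma_s(\psi)\sigma_s(f)+\sigma_s(f)\sigma_s(\bar f)\big)\gtrsim g(s),
\end{equation}
with a constant independent of $\psi$. We argue in a large symmetric box with free boundary, and then let the box grow. Let $Y$ be the conditional mean of $\sigma_s(f)$ given the spins in $\{x_1\le0\}$. By the Markov property and reflection symmetry, the left side of \eqref{eq:nonlin} is the mean of $(\sigma_s(\psi)-Y)^2$. By monotonicity, \eqref{eq:input} and \eqref{eq:g}, we have $|Y|\lesssim\sqrt{g(s)}$.

Cover $B(0,2)$ by disjoint cubes of side $\delta$, and let $\psi_i$ be the restrictions of $\psi$ to them. Let $n_i=s^{-3}\sum_y\psi_i(y/s)$. The variance of $\sigma_s(\psi_i)$ is $\gtrsim n_i^2g(3\delta s)\gtrsim n_i^2g(s)/\delta$. By Lebowitz' inequality \cite{Leb}, the Paley--Zygmund inequality and symmetry, $\sigma_s(\psi_i)$ is at least half its standard deviation with probability at least $1/24$. The remaining part of $\sigma_s(\psi)$ is nonnegative with probability at least $1/2$.

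By the FKG inequality, $\sigma_s(\psi)\gtrsim\sqrt{g(s)/\delta}$ with a probability bounded below in terms of $\delta$ alone. A sufficiently small absolute $\delta$ gives \eqref{eq:nonlin}.

\emph{A scaling limit.} By iteration and \eqref{eq:g}, it suffices to find $L>1$ such that $Lg(Lr)\le g(r)/2$ for all $r\ge1$. Suppose that for each $L$ this fails at some $r=r_L$. Then \eqref{eq:g} gives $sg(s)\simeq rg(r)$ for $s\in[r,Lr]$. Define
\[
\Gamma_L(x)=\frac1{rg(r)\log L}\int_r^{Lr}G(\lfloor sx\rfloor)\,ds,\qquad x\in\R^3 .
\]
We have $\Gamma_L(x)\lesssim|x|^{-3/2}+|x|^{-1}$. For each $t>0$ and $x\ne0$, $t\Gamma_L(tx)-\Gamma_L(x)\to0$ as $L\to\infty$. So a subsequence converges weakly to a locally integrable function $\Gamma$ that is homogeneous of degree $-1$ and $O(1/|x|)$.

The kernel $\Gamma$ inherits from $G$ the cubic symmetry and positive definiteness. It also inherits reflection positivity in the planes normal to the nine unit vectors $v$ proportional to $e_i$ or $e_i\pm e_j$ \cite{FILS}. Averaging \eqref{eq:nonlin} over $s$ shows that the associated bilinear form satisfies
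\begin{equation}\label{eq:contra}
\Gamma(\psi,\psi)-2\Gamma(\psi,f)+\Gamma(f,\bar f)\gtrsim1\qquad\text{for all admissible }\psi .
\end{equation}

\emph{Identification of the limit.} For each of the nine directions, reflection positivity gives the spectral representation \cite[Chapter 6]{GJ}
\[
\Gamma(tv+y)=\int e^{-\lambda|t|+ik\cdot y}\,\nu_v(d\lambda,dk),\qquad t\ne0,\ y\perp v,
\]
with a positive measure $\nu_v$ on $(0,\infty)\times v^\perp$. So all derivatives $\partial_v^j\Gamma$ are locally bounded off $v^\perp$. For each $x\ne0$, the directions $v$ with $x\cdot v\ne0$ span $\R^3$. By elliptic regularity, $\Gamma$ is smooth away from $0$. Hence so is $\hat\Gamma$, which is nonnegative, even and homogeneous of degree $-2$.

For $0\ne k\perp v$, the representation shows that $u\mapsto\hat\Gamma(k+\sqrt u\,v)$ is a limit of positive mixtures of the functions $1/(u+\lambda^2)$. It is therefore either zero, or positive with a concave reciprocal.

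Suppose $Z=\max_p|p|^2\hat\Gamma(p)>0$, and let $\mathcal M$ be the set of maximizers. Let $p\in\mathcal M$, and let $v$ be neither parallel nor orthogonal to $p$. On the line $p+\R v$, the function $1/\hat\Gamma-|\cdot|^2/Z$ is nonnegative and concave in $u$, and it vanishes at some $u>0$. So it vanishes identically, and the line lies in $\mathcal M$. By homogeneity and continuity, $\mathcal M$ contains a plane minus the origin.

Now repeat the argument from the points of this plane, with a direction $v$ that is neither in the plane nor normal to it. This shows that $\mathcal M$ is dense. Hence $\Gamma(x)=A/|x|$ for some $A\ge0$, which is also true if $Z=0$.

Let $\psi_0$ be the harmonic measure of the plane $\{x_1=0\}$ seen from $e_1$. Its potential $\Gamma*\psi_0$ equals $A/|x+e_1|$ on $\{x_1\ge0\}$. Therefore
\[
\Gamma(\psi_0,\psi_0)=\Gamma(\psi_0,f)=\Gamma(f,\bar f)=A/2 .
\]
The measure $\psi_0$ gives mass $1-2^{-1/2}>1/5$ to the unit disc. Truncating, shifting and mollifying it produces admissible functions along which the left side of \eqref{eq:contra} tends to $0$. This is a contradiction.
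\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
We may assume that $X$ and $Y$ are nonempty. Let $f(s,t)=\log\mu(\sigma_X=s,\sigma_Y=t)$, and define $J$ by
\[
4J=f(+,+)-f(+,-)-f(-,+)+f(-,-),
\]
where $\pm$ denote the constant configurations. Marginals of log-supermodular measures are log-supermodular \cite{KR}. So for $t\ge t''$, the function $f(\cdot,t)-f(\cdot,t'')$ is increasing, with oscillation at most $4J$. Comparing arbitrary $t,t'$ with $t''=t\wedge t'$, we get
\[
|f(s,t)-f(s,t')-f(s',t)+f(s',t')|\le8J .
\]
Hence both ratios in the lemma lie in $[e^{-8J},e^{8J}]$.

Contract $X$ to a vertex $u$ and $Y$ to a vertex $v$. The law of $(\sigma_u,\sigma_v)$ is then proportional to $\exp(J\sigma_u\sigma_v+h_u'\sigma_u+h_v'\sigma_v)$ for some $h'_u,h'_v$. After adding fields that cancel $h_u'$ and $h'_v$, the covariance of these two spins is $\tanh J$. By \eqref{eq:dss}, it is at most their zero-field correlation. By Griffiths' inequality, the latter is at most $p(\lfloor r\rfloor,\lfloor R/2\rfloor)$.

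Lemmas~\ref{lem:p} and~\ref{lem:eta} now give $\tanh J\lesssim(r/R)^{(1+\eta)/2}$. It remains to choose $K_0$ large.
\end{proof}

\begin{thebibliography}{GMW25}
\bibitem[AH69]{AH} R. Abe and A. Hatano, \emph{Dynamics of the Ising model near the transition point. II}, Progr. Theoret. Phys. 41 (1969).
\bibitem[ADC21]{ADC} M. Aizenman and H. Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021).
\bibitem[BD24]{BD} R. Bauerschmidt and B. Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[DSS23]{DSS} J. Ding, J. Song and R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).
\bibitem[FILS78]{FILS} J. Fr\"ohlich, R. Israel, E. Lieb and B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978).
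\bibitem[GJ87]{GJ} J. Glimm and A. Jaffe, \emph{Quantum physics}, 2nd ed., Springer, 1987.
\bibitem[GMW25]{GMW} P. Grazieschi, K. Matetski and H. Weber, \emph{The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$}, Probab. Theory Related Fields (2025).
\bibitem[Hal73]{Hal} B. Halperin, \emph{Rigorous inequalities for the spin-relaxation function in the kinetic Ising model}, Phys. Rev. B 8 (1973).
\bibitem[HHM72]{HHM} B. Halperin, P. Hohenberg and S. Ma, \emph{Calculation of dynamic critical properties using Wilson's expansion methods}, Phys. Rev. Lett. 29 (1972).
\bibitem[Has20]{Has} M. Hasenbusch, \emph{Dynamic critical exponent $z$ of the three-dimensional Ising universality class}, Phys. Rev. E 101 (2020), 022126.
\bibitem[HH77]{HH} P. Hohenberg and B. Halperin, \emph{Theory of dynamic critical phenomena}, Rev. Mod. Phys. 49 (1977).
\bibitem[JP21]{JP} A. Jagannath and N. Perkowski, \emph{A simple construction of the dynamical $\Phi^4_3$ model}, arXiv:2108.13335.
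\bibitem[KR80]{KR} S. Karlin and Y. Rinott, \emph{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. 10 (1980).
\bibitem[Kna88]{Kna} S. Knabe, \emph{Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets}, J. Stat. Phys. 52 (1988).
\bibitem[Leb74]{Leb} J. Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys. 35 (1974).
\bibitem[LMX26]{LMX} X. Li, W. Mei and A. Xia, \emph{Scaling relations for the three-dimensional Ising model}, arXiv:2612.27027.
\bibitem[LS12]{LS} E. Lubetzky and A. Sly, \emph{Critical Ising on the square lattice mixes in polynomial time}, Comm. Math. Phys. 313 (2012).
\bibitem[MSW25]{MSW} R. Masaoka, T. Soejima and H. Watanabe, \emph{Rigorous lower bound of the dynamical critical exponent of the Ising model}, arXiv:2502.09908.
\bibitem[MMS77]{MMS} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977).
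\bibitem[MW17]{MW} J.-C. Mourrat and H. Weber, \emph{Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$}, Comm. Pure Appl. Math. 70 (2017).
\bibitem[PW26]{PW} J. Peroni and H. Weber, \emph{Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature}, arXiv:2612.37339.
\end{thebibliography}
\end{document}
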